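\documentclass[11pt, reqno]{amsart}
\usepackage{lmodern}
\usepackage{amsmath, amsthm, amssymb, amsfonts}
\usepackage{tikz-cd}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{defnn}{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\FD}{\mathfrak{D}}
\newcommand{\FH}{\mathfrak{H}}
\newcommand{\FM}{\mathfrak{M}}
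\newcommand{\FP}{\mathfrak{P}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\Hbar}{\overline{H}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\age}{\mathrm{age}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Gromov--Witten theory of symmetric products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a smooth projective variety $X$, we express the Gromov--Witten classes of the orbifold symmetric product $[X^{(n)}]$ through those of $X$. The formula holds in all genera, all degrees and all twisted sectors, and it lifts to Chow groups. It defines a symmetric power of an arbitrary cohomological field theory.

We prove that this operation commutes with the Givental group: an $R$-matrix acts on cycles of length $k$ by $R(z/k)$. If the quantum cohomology of $X$ is generically semisimple, we obtain a closed graph sum for the whole theory of $[X^{(n)}]$ in terms of the $R$-matrix of $X$ and characters of symmetric groups.
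\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}
Let $X$ be a smooth projective variety. In \cite{N22}, Nesterov proved a wall-crossing formula between the orbifold Gromov--Witten (GW) theory of $[X^{(n)}]$ and the relative GW theory of $X\times C_{g,N}$ over $\Mbar_{g,N}$. For a surface, this is one side of a square whose other two corners are the GW theory of the Hilbert scheme of points and the theory of stable pairs. The wall-crossing compares the two theories, but it does not evaluate either of them.

In this article we evaluate the first one. The answer requires only the GW classes of $X$ and the two projections from a space of admissible covers,
\[
\begin{tikzcd}[row sep=small]
 & Adm \arrow[dl,swap,"\sigma"] \arrow[dr,"\tau"] & \\
\Mbar^{\bullet} & & \Mbar_{g,N}
\end{tikzcd}
\]
which send a cover to its possibly disconnected source and to its target. There are no correction terms, and nothing is assumed about $X$.

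\subsection{Analogy}
A map from a curve $C$ to $X^n$ is a map to $X$ from the trivial cover $C\sqcup\dots\sqcup C$. By Behrend's product formula \cite{B99}, the GW classes of $X^n$ are therefore products of $n$ classes of $X$, one for each sheet. A map to $[X^{(n)}]$ is a map to $X$ from an arbitrary cover of degree $n$. One expects to get its classes by multiplying over the components of the cover and summing over all covers. In conformal field theory this is the rule for permutation orbifolds \cite{DMVV,Ban}.

The rule is not immediate for virtual classes. A rational tail of the source, on which the map to $X$ is non-constant, forces a rational tail of the target, and hence rational components on all other sheets. The moduli space of maps to $[X^{(n)}]$ is thus not a fiber product of $Adm$ with a space of maps to $X$. We show that it is virtually birational to one.

\subsection{Definition}
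Let $\Omega$ be a cohomological field theory (CohFT) with a unit $\one$ on a super vector space $H$ with a pairing $\eta$. Let $\CF_n(H)$ be the weight $n$ part of the free supercommutative algebra on symbols $\sa_k(\delta)$ of weight $k\geq1$, linear in $\delta\in H$. It is spanned by the monomials
\[
\sa(\vec\mu)=\sa_{\mu_1}(\delta_1)\cdots\sa_{\mu_\ell}(\delta_\ell),\qquad \vec\mu=((\mu_1,\delta_1),\dots,(\mu_\ell,\delta_\ell)),
\]
where $\mu$ is a partition of $n$. If $H=H^*(X)$, then $\CF_n(H)$ is the orbifold cohomology of $[X^{(n)}]$.

Given partitions $\mu^1,\dots,\mu^N$, let $Adm$ be the space of admissible covers of $N$-marked curves of genus $g$ with these profiles over the markings and no other branching, such that the points over the markings are labelled. We write $\Omega^\bullet$ for the product of the classes of $\Omega$ over the connected components of a curve.

\begin{defnn}
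The $n$-th symmetric power of $\Omega$ is given by
\begin{equation}\label{eq:def}
(\Sym^n\Omega)_{g,N}\big(\sa(\vec\mu^1),\dots,\sa(\vec\mu^N)\big):=\tau_*\big(\sigma^*\Omega^\bullet(\delta^i_j)\cap[Adm]\big),
\end{equation}
where $\delta^i_j$ is inserted at the $j$-th point over the $i$-th marking.
\end{defnn}

By Proposition \ref{prop:cohft}, this is a CohFT with a unit.

\subsection{Main results}
Let $\Omega^X$ and $\Omega^{[X^{(n)}]}$ be the CohFTs given by GW theory.

\begin{thmA}
For every smooth projective variety $X$ and every $n\geq1$,
\[
\Omega^{[X^{(n)}]}=\Sym^n\Omega^X.
\]
\end{thmA}

This follows from an equality of virtual classes in a Chow group, Theorem \ref{thm:vir}. The next result makes the right-hand side computable. For a symplectic series $R(z)\in \mathrm{Id}+z\End(H)[\![z]\!]$ and for $t\in H$, put
\[
R^{(n)}(z)\prod_j\sa_{\mu_j}(\delta_j):=\prod_j\sa_{\mu_j}\big(R(z/\mu_j)\delta_j\big),\qquad t^{(n)}:=\frac{\sa_1(t)\,\sa_1(\one)^{n-1}}{(n-1)!}.
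\]
We denote the unit-preserving Givental action by $R.\Omega$, and the shift by an even formal vector $t$ by $\Omega^t$.

\begin{thmB}
For all CohFTs with units, not necessarily semisimple, we have
\begin{align*}
\Sym^n(R.\Omega)&=R^{(n)}.\Sym^n\Omega,\\
\Sym^n(\Omega^t)&=(\Sym^n\Omega)^{t^{(n)}},\\
\Sym^n(\Omega'\oplus\Omega'')&=\bigoplus_{a+b=n}\Sym^a\Omega'\otimes\Sym^b\Omega''.
\end{align*}
\end{thmB}

Hence any decomposition of the theory of $X$ by the Givental group induces an explicit decomposition of the theory of $[X^{(n)}]$. Teleman's theorem \cite{Te} provides such a decomposition in the semisimple case.

\begin{thmC}
The quantum cohomology of $[X^{(n)}]$ is semisimple at $t^{(n)}$ if and only if that of $X$ is semisimple at $t$. In this case, if $R$ is the $R$-matrix of $X$ at $t$, then
\[
\big(\Omega^{[X^{(n)}]}\big)^{t^{(n)}}=R^{(n)}.\,\omega^{(n)},
\]
where $\omega^{(n)}$ is the topological field theory given by the character formula \eqref{eq:char}.
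\end{thmC}

This applies, for example, to all smooth projective toric varieties, whose big quantum cohomology is generically semisimple \cite{Ir}.

\subsection{Applications}
In Section \ref{sec:app} we also obtain the following.
\begin{itemize}
\item The small quantum cohomology ring of $[X^{(n)}]$, for every $X$. It is given by the construction of Lehn and Sorger \cite{LS}, applied to the quantum cohomology of $X$.
\item All descendent invariants of $[X^{(n)}]$ in the stable range, in all extended degrees. These are the invariants at $\epsilon=1$ in the wall-crossing of \cite{N22}.
\item If the GW classes of $X$ are tautological, then so are those of $[X^{(n)}]$. This covers symmetric products of all curves and of all complete intersections in projective spaces.
\end{itemize}

\subsection{Earlier work}
The description of maps to $[X^{(n)}]$ by covers was used by Costello \cite{Co} in the opposite direction, to express the higher-genus invariants of $X$ by genus-$0$ invariants of its symmetric products. The proof of Theorem A follows his method and that of \cite{B99}. In degree $0$, the three-point case of Theorem A is the description of the orbifold ring in \cite{FG}. Symmetric powers of Frobenius algebras were studied in \cite{LS,Ka}.

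Explicit calculations were made for $[(\p^2)^{(2)}]$ in \cite{Wi}, for symmetric products of $A_r$-surfaces in \cite{CG}, and for those of $\p^r$ in genus $0$ in \cite{Si}. The theory of $[(\BC^2)^{(n)}]$ was determined in all genera in \cite{PT}. For a projective surface, the degree $0$ theory is reduced to that of $\BC^2$ in \cite{N26}.

We should be plain about what is not achieved here. The main motivation of \cite{N22} is the crepant resolution conjecture for Hilbert schemes of points, and we do not prove it. Our results determine its orbifold side. Moreover, the input of Theorem A consists of the GW \emph{classes} of $X$. The numerical descendent invariants of $X$ suffice for $g=0$, see Corollary \ref{cor:taut}, but we do not know whether they always suffice for $g>0$.

\subsection{Notation and conventions}
We work over $\BC$. Cohomology and Chow groups have rational coefficients, extended by Novikov variables and formal parameters when needed. On smooth proper stacks we identify homology with cohomology. Permutations of odd classes carry the Koszul sign, which we do not write. We always assume that $2g-2+N>0$.

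For a partition $\mu$ of $n$, we denote by $\ell(\mu)$ its length and by $\Aut(\mu)$ the group permuting its equal parts. We set
\[
\age(\mu)=n-\ell(\mu),\qquad c_\mu=\frac{\prod_j\mu_j}{|\Aut(\mu)|}.
\]
All $\psi$-classes refer to coarse curves.

\section{Symmetric powers of field theories}\label{sec:sym}

\subsection{The state space}
Recall that a CohFT with a unit consists of even, $S_N$-equivariant maps
\[
\Omega_{g,N}\colon H^{\otimes N}\to H^*(\Mbar_{g,N})
\]
subject to two axioms. By the \emph{splitting axiom}, the pullback of $\Omega$ along a gluing map is obtained by inserting the bivector $\eta^{-1}$ at the node. By the \emph{unit axiom}, $\Omega_{g,N+1}(\dots,\one)$ is the pullback of $\Omega_{g,N}$, and $\Omega_{0,3}(\delta,\delta',\one)=\eta(\delta,\delta')$.

We give $\CF_n(H)$ the pairing
\begin{equation}\label{eq:pairing}
\eta_n\Big(\prod_j\sa_{\mu_j}(\delta_j),\prod_j\sa_{\nu_j}(\delta'_j)\Big)=\sum_{w}\prod_j\frac{\eta(\delta_j,\delta'_{w(j)})}{\mu_j},
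\end{equation}
where $w$ runs through the bijections with $\nu_{w(j)}=\mu_j$ for all $j$. For bivectors $b_1,\dots,b_{\ell(\nu)}\in H\otimes H$, let
\[
\sa_\nu[b_1,\dots,b_{\ell(\nu)}]\in\CF_n(H)\otimes\CF_n(H)
\]
be the product of the elements $(\sa_{\nu_j}\otimes\sa_{\nu_j})(b_j)$. Then
\begin{equation}\label{eq:inverse}
\eta_n^{-1}=\sum_{\nu}c_\nu\,\sa_\nu[\eta^{-1},\dots,\eta^{-1}].
\end{equation}
The unit will be $\one_n:=\sa_1(\one)^n/n!$.

\subsection{Admissible covers}
Fix partitions $\underline\mu=(\mu^1,\dots,\mu^N)$ of $n$. Let $Adm=Adm_g(\underline\mu)$ be the stack of admissible covers \cite{HM}
\[
P\to(C,x_1,\dots,x_N),
\]
where $C$ is stable of genus $g$, the profile over $x_i$ is $\mu^i$, and there is no other branching in the smooth locus. The points $p^i_j$ over $x_i$ are labelled, so that $p^i_j$ has ramification index $\mu^i_j$. The curve $P$ may be disconnected. It is stable with the markings $p^i_j$, and it defines a point of the smooth stack $\Mbar^\bullet$ of possibly disconnected stable curves with these markings. The genus $h=1-\chi(\CO_P)$ is given by
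\begin{equation}\label{eq:RH}
h-1=n(g-1)+\tfrac12\sum_i\age(\mu^i).
\end{equation}

We use two standard facts.
\begin{itemize}
\item The versal deformation of a cover is obtained from that of $C$ by adjoining, for each node $y$ of $P$, a variable $t_y$ with
\begin{equation}\label{eq:local}
t_y^{k_y}=t_x.
\end{equation}
Here $x$ is the image of $y$, $k_y$ is the ramification index at $y$, and $t_x$ and $t_y$ are the smoothing parameters of the nodes \cite[Section 4]{HM}. In particular, $\tau$ is proper, quasi-finite and flat, and smooth covers are dense.
\item The normalisation $\Hbar$ of $Adm$ is the smooth stack of twisted stable maps to $BS_n$ with the same labels \cite{ACV}.
\end{itemize}
Since $[\Hbar]$ pushes forward to $[Adm]$, either stack can be used in \eqref{eq:def}.

The logarithmic dualising sheaf of $P$ is the pullback of that of $C$. Also, the cotangent line at $x_i$ is the $\mu^i_j$-th power of the cotangent line at $p^i_j$, so
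\begin{equation}\label{eq:psi}
\sigma^*\psi_{p^i_j}=\frac{1}{\mu^i_j}\,\tau^*\psi_i.
\end{equation}

\subsection{Gluing}
Let $\xi\colon\Mbar^\partial_{g,N}\to\Mbar_{g,N}$ be the stack of stable curves with a chosen node and an ordering of its branches. It is the disjoint union of the sources of all gluing maps. Define $\xi_\bullet\colon\Mbar^{\bullet,\partial}\to\Mbar^\bullet$ in the same way.

For a partition $\nu$ of $n$, let $Adm_\nu$ be the stack of labelled admissible covers of the normalisation at the chosen node of a curve in $\Mbar^\partial_{g,N}$, with profile $\nu$ over both branches. Gluing the points with equal labels gives
\[
\iota_\nu\colon Adm_\nu\to Adm\times_{\Mbar_{g,N}}\Mbar^\partial_{g,N}.
\]
If we instead remember the $j$-th new node of the source, we get
\[
\iota_{\nu,j}\colon Adm_\nu\to Adm\times_{\Mbar^\bullet}\Mbar^{\bullet,\partial}.
\]

\begin{lemma}\label{lem:glue}
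We have
\[
\xi^![Adm]=\sum_\nu c_\nu\,\iota_{\nu*}[Adm_\nu],\qquad
\xi_\bullet^![Adm]=\sum_\nu c_\nu\sum_{j}\frac1{\nu_j}\,\iota_{\nu,j*}[Adm_\nu].
\]
\end{lemma}
\textit{Proof.} The two fiber products are locally the divisors $t_x=0$ and $t_y=0$ in $Adm$. Since smooth covers are dense, the Gysin classes are their fundamental cycles. At a generic point the target has a single node $x$. Let $\nu$ be the profile over $x$, and let $y_1,\dots,y_\ell$ be the nodes over it. By \eqref{eq:local}, the divisor $t_x=0$ has multiplicity $\prod_l\nu_l$, and the divisor $t_{y_j}=0$ has multiplicity $\prod_{l\neq j}\nu_l$. Finally, there are $|\Aut(\nu)|$ ways to label the nodes over $x$.
\qed

\subsection{Forgetting a point}
Let $\pi\colon\Mbar_{g,N+1}\to\Mbar_{g,N}$ and $\pi_\bullet\colon\Mbar^{\bullet,+}\to\Mbar^\bullet$ be the universal curves, and let $\psi_+$ be the $\psi$-class of the extra point on $\Mbar^{\bullet,+}$. Below, $v$ stands for the list $\sa(\vec\mu^1),\dots,\sa(\vec\mu^N)$.

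\begin{lemma}\label{lem:forget}
For $\delta\in H$ and $m\geq0$, we have
\[
\pi_*\Big(\psi_{N+1}^m\,(\Sym^n\Omega)_{g,N+1}(v,\delta^{(n)})\Big)=\tau_*\sigma^*\pi_{\bullet*}\Big(\psi_+^m\,\Omega^\bullet(\delta^i_j,\delta)\Big).
\]
\end{lemma}
\textit{Proof.} Let $\Hbar'$ be the stack associated to $(\underline\mu,(1^n))$, and let
\[
\CU=\Hbar\times_{\Mbar^\bullet}\Mbar^{\bullet,+}
\]
be the universal source curve over $\Hbar$. Forgetting $x_{N+1}$ and remembering the first point over it defines a proper morphism $\phi\colon\Hbar'\to\CU$ of degree $(n-1)!$.

By the unit axiom, $\Omega^\bullet(\delta^i_j,\delta,\one,\dots,\one)$ on $\Hbar'$ is the pullback along $\phi$ of $\Omega^\bullet(\delta^i_j,\delta)$. The classes $\psi_{N+1}$ and $\psi_+$ are the first Chern classes of the logarithmic dualising sheaves of the two universal curves. Hence $\psi_{N+1}=\phi^*\psi_+$ on $\Hbar'$. The degree of $\phi$ cancels the denominator of $\delta^{(n)}$, and the claim follows from the projection formula and base change for the flat morphism $\pi_\bullet$.
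\qed

\subsection{The axioms}

\begin{prop}\label{prop:cohft}
The classes $\Sym^n\Omega$ form a CohFT on $(\CF_n(H),\eta_n)$ with the unit $\one_n$. Moreover,
\[
\Sym^n(\Omega'\oplus\Omega'')=\bigoplus_{a+b=n}\Sym^a\Omega'\otimes\Sym^b\Omega'',
\]
where $\Sym^0$ is the trivial theory.
\end{prop}
\textit{Proof.} Relabelling the points in a fiber shows that \eqref{eq:def} is well defined on $\CF_n(H)$, and it is clearly $S_N$-equivariant. On $Adm_\nu$, the class $\sigma^*\Omega^\bullet$ is obtained by inserting $\eta^{-1}$ at each of the $\ell(\nu)$ new nodes. The splitting axiom therefore follows from the first formula of Lemma \ref{lem:glue} and from \eqref{eq:inverse}.

The morphism $\Hbar'\to\Hbar\times_{\Mbar_{g,N}}\Mbar_{g,N+1}$ has degree $n!$. This and the unit axiom for $\Omega$ show that inserting $\one_n$ is pullback along $\pi$. A cover of $\p^1$ branched over two points is a union of covers $z\mapsto z^k$, each with automorphism group $\BZ/k$. Hence inserting $\one_n$ into the three-point function gives \eqref{eq:pairing}.

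For the last claim, note that $\CF_n(H'\oplus H'')=\bigoplus\CF_a(H')\otimes\CF_b(H'')$. The class $(\Omega'\oplus\Omega'')^\bullet$ is a sum over all ways to assign one of the two summands to each connected component of the source, compatibly with the insertions. A cover with such an assignment is a pair of covers of the same target, of degrees $a$ and $b$. These pairs form the fiber product over $\Mbar_{g,N}$ of two spaces of admissible covers. Both are flat over $\Mbar_{g,N}$, so the pushforward from the fiber product is the product of the pushforwards.
\qed

\section{Virtual fundamental classes}\label{sec:vir}

\subsection{Maps to a symmetric product}
Let $\FH$ be the stack of representable maps from prestable twisted curves to $BS_n$, with profiles $\underline\mu$ and with labels as above. It is smooth, and smooth curves are dense in it \cite{ACV,Ol}. An object of $\FH$ is an \'etale cover $\CP\to\CC$ of degree $n$, and we denote the coarse curves by $P\to C$.

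For a projective scheme $Y$, a lift of $\CC\to BS_n$ to $[Y^{(n)}]$ is the same as a map $P\to Y$. The lift is stable if and only if the following holds.
\begin{itemize}
\item[$(*)$] Over every unstable component of $C$ there is a component of $P$ on which the map to $Y$ is non-constant.
\end{itemize}
An unstable component of $C$ is rational with at most two special points. The same is then true for every component of $P$ over it.

Let $\vec\CK_\beta$ be the stack of labelled twisted stable maps to $[X^{(n)}]$ for which $f\colon P\to X$ has degree $\beta\in H_2(X,\BZ)$. The pullback to $\CC$ of the tangent bundle of $[X^{(n)}]$ is the pushforward of $f^*T_X$ from $\CP$. Hence the obstruction theory of \cite{AGV} relative to $\FH$ is given by $R\Gamma(P,f^*T_X)$.

Let $\rho\colon\vec\CK_\beta\to\Mbar_{g,N}$ be the stabilisation of $C$. The GW classes of $[X^{(n)}]$ are
\begin{equation}\label{eq:gw}
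\Omega^{[X^{(n)}]}_{g,N}(v)=\sum_\beta Q^\beta\,\rho_*\Big(\prod_{i,j}\ev_{p^i_j}^*\delta^i_j\cap[\vec\CK_\beta]^{\vir}\Big).
\end{equation}
This is the normalisation of \cite[Section 2]{N22}, where the orbifold class $\lambda(\vec\mu)$ corresponds to $\sa(\vec\mu)/|\Aut(\mu)|$.

Let $\FM$ be the stack of possibly disconnected prestable curves of genus $h$ with the markings $p^i_j$, all of whose connected components admit a stabilisation. Let $M_\beta$ be the stack of stable maps of degree $\beta$ from such curves to $X$, and put
\[
F:=\Hbar\times_{\Mbar^\bullet}M_\beta.
\]
We can stabilise an object of $\vec\CK_\beta$ in two ways: as a map to $BS_n$ \cite[Section 9]{AV}, and as a map $P\to X$. The two resulting source curves have the same stabilisation, namely that of the marked curve $P$. This defines a morphism of proper Deligne--Mumford stacks
\[
c\colon\vec\CK_\beta\to F.
\]

\begin{thm}\label{thm:vir}
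In the Chow group of $F$, we have
\[
c_*[\vec\CK_\beta]^{\vir}=\sigma^![M_\beta]^{\vir}.
\]
\end{thm}

The Gysin map $\sigma^!$ exists because $\Hbar$ and $\Mbar^\bullet$ are smooth. To prove the theorem, we show that $c$ is the base change of a proper birational morphism which does not depend on $X$.

\subsection{Contractions}
A morphism $q\colon P\to P'$ of marked prestable curves is a \emph{contraction} if it preserves the markings and $Rq_*\CO_P=\CO_{P'}$. Equivalently, it contracts some trees of rational curves to points. Let $\FD$ be the stack of data
\[
(\CP\to\CC,\ q\colon P\to P'),
\]
where the cover is in $\FH$, the curve $P'$ is in $\FM$, and $q$ is a contraction which satisfies $(*)$ with $Y=P'$.

\begin{lemma}\label{lem:D}
The projection $\FD\to\FH$ is \'etale, and the projection $\FD\to\FM$ is proper and of Deligne--Mumford type.
\end{lemma}
\textit{Proof.} Let $\widetilde P$ be an infinitesimal deformation of $P$. Since $R^1q_*\CO_P=0$, the sheaf $q_*\CO_{\widetilde P}$ defines a flat deformation of $P'$, to which $q$ extends as a contraction. Every extension of $q$ as a contraction is of this form, and the markings of $P'$ are the images of those of $P$. Condition $(*)$ is open. This proves the first claim. In particular, $\FD$ is smooth, and the locus $\FD^\circ$ where $P$ is smooth is dense.

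For the second claim, consider the stack over $\FM$ whose fiber over $P'$ consists of labelled twisted stable maps to $[P'^{(n)}]$ for which $P\to P'$ has degree one on each component of $P'$. It is proper and of Deligne--Mumford type over $\FM$ by \cite[Theorem 1.4.1]{AV}. Its closed substack $\mathfrak{Z}$ on which the markings are preserved contains $\FD$ as an open substack. It remains to show that $\FD$ is closed in $\mathfrak Z$.

As $\FD^\circ$ is dense in $\FD$, it is enough to consider a family in $\mathfrak Z$ over a discrete valuation ring with generic fiber in $\FD^\circ$. The generic fiber of $q$ is then an isomorphism of smooth curves. The total spaces of $P$ and $P'$ are normal surfaces with at worst $A_k$-singularities, and $q$ is proper and birational. These singularities are rational, so $Rq_*\CO_P=\CO_{P'}$. Both families are flat, hence the same equality holds on the special fiber.
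\qed

\medskip
Put $\FP:=\Hbar\times_{\Mbar^\bullet}\FM$. Stabilising the cover and remembering $P'$ defines a morphism $d\colon\FD\to\FP$.

\begin{lemma}\label{lem:birational}
The stack $\FP$ is pure-dimensional with $[\FP]=\sigma^![\FM]$. The morphism $d$ is proper, and it is an isomorphism between dense open substacks.
\end{lemma}
\textit{Proof.} The stabilisation morphism $\FM\to\Mbar^\bullet$ is flat \cite{B97}, of relative dimension $0$. Hence $\FP$ is flat over $\Hbar$, which gives the first claim. It also shows that the generic points of $\FP$ lie over smooth covers. In the fiber of $\FM\to\Mbar^\bullet$ over a smooth curve, the curves with rational trees attached form strata of negative dimension. Therefore the locus $\FP^\circ$ where $P'$ is smooth is dense in $\FP$.

Suppose that $P'$ is smooth in an object of $\FD$. Its components are stable, so $q$ contracts all components of $P$ that lie over unstable components of $C$. By $(*)$, the curve $C$ is stable. Then $P$ is stable, and $q$ is an isomorphism. Thus $d^{-1}(\FP^\circ)=\FD^\circ$, and both $\FD^\circ$ and $\FP^\circ$ are the stack of smooth covers.

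Finally, $d$ is proper because $\FD\to\FM$ is proper and $\FP\to\FM$ is separated.
\qed

\subsection{Proof of Theorem \ref{thm:vir}}
Consider the diagram
\begin{equation}\label{eq:squares}
\begin{tikzcd}
\vec\CK_\beta \arrow[r,"c"] \arrow[d] & F \arrow[r] \arrow[d] & M_\beta \arrow[d]\\
\FD \arrow[r,"d"] & \FP \arrow[r] & \FM,
\end{tikzcd}
\end{equation}
where the left vertical arrow takes for $q$ the stabilisation of $f\colon P\to X$. A component on which $f$ is non-constant is not contracted by $q$, so $(*)$ for $X$ implies $(*)$ for $P'$.

The right square is cartesian by definition. To see that the outer square is cartesian, take an object of $\FD$ and a stable map $f'\colon P'\to X$, and put $f=f'\circ q$. Over an unstable component of $C$ there is a component of $P$ which is not contracted by $q$. Its image is an unstable component of $P'$, so $f'$ is non-constant on it. Hence $f$ satisfies $(*)$. Moreover, $q$ is the stabilisation of $f$, because $f'$ is stable. This construction is inverse to the morphism $\vec\CK_\beta\to\FD\times_\FM M_\beta$. It follows that the left square is cartesian as well.

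Since $\FD\to\FH$ is \'etale, the class $[\vec\CK_\beta]^{\vir}$ is defined by the obstruction theory $R\Gamma(P,f^*T_X)$ relative to $\FD$. As $q$ is a contraction, we have
\[
R\Gamma(P,f^*T_X)=R\Gamma(P',f'^*T_X),
\]
compatibly with the maps to the cotangent complexes, exactly as in \cite{B99,Co}. Thus the obstruction theories of all vertical arrows in \eqref{eq:squares} are pulled back from that of $M_\beta\to\FM$.

We may replace $\FM$ by an open substack of finite type which contains the image of $M_\beta$. Costello's pushforward formula states that, in a cartesian square with compatible relative obstruction theories, the virtual class pushes forward to the virtual class if the morphism of bases is proper, of Deligne--Mumford type and of pure degree one. See \cite[Theorem 5.0.1]{Co} and its corrected form in \cite{HW}. By Lemmas \ref{lem:D} and \ref{lem:birational}, it applies to the left square. We obtain that $c_*[\vec\CK_\beta]^{\vir}$ is the virtual pullback of $[\FP]=\sigma^![\FM]$. Virtual pullbacks commute with Gysin maps \cite{Ma}, so this class is $\sigma^![M_\beta]^{\vir}$.
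\qed

\subsection{Proof of Theorem A}
The evaluation morphisms in \eqref{eq:gw} factor through $M_\beta$, and $\rho$ factors through $\tau\colon\Hbar\to\Mbar_{g,N}$. Cap the equality of Theorem \ref{thm:vir} with the insertions and push it forward to $\Hbar$. Proper pushforward commutes with $\sigma^!$, so after summing over $\beta$ we get $\sigma^*(\Omega^X)^\bullet(\delta^i_j)$. Pushing forward along $\tau$ gives \eqref{eq:def}.
\qed

\section{The Givental group}\label{sec:giv}

\subsection{The infinitesimal action}
We follow the conventions of \cite[Section 2]{PPZ}. The theory $R.\Omega$ is a sum over stable graphs. A leg carries $R^{-1}(\psi)$, an edge carries
\[
\frac{\eta^{-1}-\big(R^{-1}(\psi')\otimes R^{-1}(\psi'')\big)\eta^{-1}}{\psi'+\psi''},
\]
and a vertex carries $\Omega$ translated by $z\big(\one-R^{-1}(z)\one\big)$. This is an action of the group of even symplectic series on CohFTs with a unit.

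Write $R=e^{r}$, and put
\[
E_r(z,w)=\frac{\big(r(z)\otimes1+1\otimes r(w)\big)\eta^{-1}}{z+w}.
\]
The derivative of $e^{sr}.\Omega$ at $s=0$ is the linear expression
\begin{multline}\label{eq:inf}
(r.\Omega)(\delta_1,\dots,\delta_N)=-\sum_i\Omega(\dots,r(\psi_i)\delta_i,\dots)\\
+\pi_*\Omega\big(\delta_1,\dots,\delta_N,\psi_{N+1}r(\psi_{N+1})\one\big)
+\tfrac12\,\xi_*\Omega^\bullet\big(\delta_1,\dots,\delta_N,E_r(\psi',\psi'')\big).
\end{multline}

Let $r^{(n)}(z)$ be the derivation which sends $\sa_k(\delta)$ to $\sa_k(r(z/k)\delta)$. It is infinitesimally symplectic for $\eta_n$, and $(e^{sr})^{(n)}=e^{sr^{(n)}}$.

\begin{lemma}\label{lem:inf}
For every CohFT $\Omega$ with a unit,
\[
\frac{d}{ds}\Big|_{s=0}\Sym^n(e^{sr}.\Omega)=r^{(n)}.\Sym^n\Omega.
\]
\end{lemma}
\textit{Proof.} By the Leibniz rule, the derivative of $(e^{sr}.\Omega)^\bullet$ is given by \eqref{eq:inf} on $\Mbar^\bullet$, with $\pi_\bullet$ and $\xi_\bullet$ in place of $\pi$ and $\xi$. We apply $\tau_*\sigma^*$ to the three terms separately.

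\textit{Legs.} By \eqref{eq:psi}, the operator $r(\psi_{p^i_j})$ becomes $r(\psi_i/\mu^i_j)$. Summing over $j$ gives $r^{(n)}(\psi_i)\sa(\vec\mu^i)$.

\textit{Translation.} We have $r^{(n)}(z)\one_n=(r(z)\one)^{(n)}$. The two translation terms therefore agree by Lemma \ref{lem:forget}, applied to each coefficient of $zr(z)\one$.

\textit{Edges.} For every $k\geq1$,
\[
\frac{\big(r(z/k)\otimes1+1\otimes r(w/k)\big)\eta^{-1}}{z+w}=\frac1k\,E_r(z/k,w/k).
\]
Together with \eqref{eq:inverse}, this gives
\begin{equation}\label{eq:edge}
E_{r^{(n)}}(z,w)=\sum_\nu c_\nu\sum_j\frac1{\nu_j}\,\sa_\nu\big[\eta^{-1},\dots,E_r(z/\nu_j,w/\nu_j),\dots,\eta^{-1}\big],
\end{equation}
with $E_r$ in the $j$-th place. On the other hand, by the second formula of Lemma \ref{lem:glue}, the pullback along $\sigma$ of $\xi_{\bullet*}\Omega^\bullet(\dots,E_r)$ is a sum over $\nu$ and $j$ of classes on $Adm_\nu$, with the coefficients $c_\nu/\nu_j$. In the term $(\nu,j)$, the $j$-th node over the chosen node of the target carries $E_r$. By \eqref{eq:psi}, its arguments are $\psi'/\nu_j$ and $\psi''/\nu_j$, where $\psi'$ and $\psi''$ now belong to the target. By the splitting axiom for $\Omega$, the other nodes in this fiber carry $\eta^{-1}$. Comparing with \eqref{eq:edge}, we find that the pushforward along $\tau$ is
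\[
\xi_*(\Sym^n\Omega)^\bullet\big(v,E_{r^{(n)}}(\psi',\psi'')\big).
\]
This is twice the edge term of $r^{(n)}.\Sym^n\Omega$, as required.
\qed

\subsection{Proof of Theorem B}
Each $e^{sr}.\Omega$ is a CohFT with a unit. Applying Lemma \ref{lem:inf} to it, we see that
\[
\Sym^n(e^{sr}.\Omega)\quad\text{and}\quad e^{sr^{(n)}}.\Sym^n\Omega
\]
both solve the linear equation $\frac{d}{ds}\Phi=r^{(n)}.\Phi$, with the same value at $s=0$. For fixed $g$ and $N$, they are polynomial in $s$. Hence they are equal, and $s=1$ gives the first formula.

The shifted theory is
\[
\Omega^t_{g,N}(\dots)=\sum_{m\geq0}\frac1{m!}\,\pi^m_*\,\Omega_{g,N+m}(\dots,t,\dots,t),
\]
where $\pi^m$ forgets the last $m$ points. It is a CohFT with the same unit, and $\frac{d}{ds}\Omega^{st}=\pi_*\Omega^{st}(\dots,t)$. By the Leibniz rule and Lemma \ref{lem:forget} with $m=0$, the family $\Sym^n(\Omega^{st})$ solves the equation $\frac{d}{ds}\Phi=\pi_*\Phi(\dots,t^{(n)})$. So does $(\Sym^n\Omega)^{st^{(n)}}$, which proves the second formula. The third one is contained in Proposition \ref{prop:cohft}.
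\qed

\section{Applications}\label{sec:app}

\subsection{Quantum cohomology}
Let $\star$ be the quantum product of $X$ at a point $t$, and let $\mathsf e$ be the image of $\eta^{-1}$ under $\star$. At $Q=0$ and $t=0$, the class $\mathsf e$ is the Euler class of $X$.

\begin{cor}\label{cor:ring}
The three-point functions of $[X^{(n)}]$ at $t^{(n)}$ are
\begin{equation}\label{eq:three}
\big\langle\sa(\vec\mu^1),\sa(\vec\mu^2),\sa(\vec\mu^3)\big\rangle=\sum_{P\to\p^1}\frac1{|\Aut(P/\p^1)|}\prod_{B\subseteq P}\int_X\mathsf e^{\star g(B)}\star\prod^{\star}_{p^i_j\in B}\delta^i_j.
\end{equation}
The sum runs over labelled covers with profiles $\mu^1,\mu^2,\mu^3$ over $0,1,\infty$, and the outer product runs over the connected components of $P$. Quantum multiplication by $\delta^{(n)}$ is the derivation
\begin{equation}\label{eq:derivation}
\sa_k(\gamma)\mapsto k\,\sa_k(\delta\star\gamma).
\end{equation}
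\end{cor}
\textit{Proof.} Apply Theorems A and B with $(g,N)=(0,3)$. The stack $Adm$ has dimension $0$, so only the degree $0$ part of $(\Omega^X)^t$ contributes. By the splitting axiom, this part is the integral in \eqref{eq:three}.

If $\mu^3=(1^n)$, all components are of the form $z\mapsto z^k$. Among the $n!$ labellings of the fiber over $\infty$, exactly $k\,(n-1)!$ put the first point on a given component of degree $k$. Comparing with \eqref{eq:pairing} gives \eqref{eq:derivation}.
\qed

\medskip
Formula \eqref{eq:three} is the product of \cite{LS,FG}, with the cup product and the Euler class replaced by their quantum versions. If $S$ is a toric del Pezzo surface, the three-point crepant resolution theorem of \cite{N22} identifies this ring, for $t=0$, with the small quantum cohomology of $S^{[n]}$ at $y=-1$.

\subsection{Descendents}
Let $\mathsf S(z)$ be the fundamental solution of the small quantum connection of $X$, given by the two-point descendent invariants. For a divisor $D$, let $\partial_DQ^\beta=(D\cdot\beta)Q^\beta$. Then $\mathsf S$ is the unique solution of
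\[
z\partial_D\mathsf S=(D\star)\,\mathsf S-\mathsf S\,(D\cup),\qquad\mathsf S|_{Q=0}=\mathrm{Id}.
\]
Uniqueness holds because, for $D$ ample, the equation determines the coefficient of $Q^\beta$ from those of smaller degree.

\begin{cor}\label{cor:desc}
The fundamental solution of $[X^{(n)}]$ is
\[
\prod_j\sa_{\mu_j}(\delta_j)\mapsto\prod_j\sa_{\mu_j}\big(\mathsf S(z/\mu_j)\delta_j\big).
\]
Consequently, all descendent invariants of $[X^{(n)}]$ in the stable range, in all extended degrees, are determined by $\Omega^X$.
\end{cor}
\textit{Proof.} The class $D^{(n)}$ is an untwisted divisor class of degree $D\cdot\beta$ on $\vec\CK_\beta$. By \eqref{eq:derivation} and its specialisation at $Q=0$, the displayed operator solves the same equation with $D^{(n)}$ in place of $D$. Uniqueness gives the first claim.

Descendent invariants are obtained from the CohFT and the fundamental solution by the ancestor--descendent formula \cite{KM}, whose proof applies to twisted maps and coarse $\psi$-classes. Finally, invariants of extended degree $(\beta,\mathsf m)$ are obtained by inserting $\mathsf m$ copies of
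\[
I_{(2)}=\frac{\sa_2(\one)\,\sa_1(\one)^{n-2}}{(n-2)!}
\]
and dividing by $\mathsf m!$.
\qed

\subsection{Semisimple targets}
We pass to an algebraically closed field containing the coefficients. Suppose that the quantum cohomology of $X$ at $t$ is semisimple, with idempotents $e_1,\dots,e_m$. Put $\Delta_a=\eta(e_a,e_a)^{-1}$, and choose square roots of these elements.

Let $\underline\lambda=(\lambda_1,\dots,\lambda_m)$ be a tuple of partitions of sizes $n_a$ with $\sum n_a=n$. We write $\chi^{\lambda}$ for the irreducible character associated to $\lambda$, and we define
\[
\Delta_{\underline\lambda}=\prod_a\Delta_a^{n_a}\Big(\frac{n_a!}{\dim\lambda_a}\Big)^2.
\]
The space $\CF_n(H)$ has a basis of monomials $\prod_a\prod_j\sa_{\mu_{a,j}}(e_a)$, indexed by tuples of partitions $(\mu_1,\dots,\mu_m)$ of total size $n$. Let $\chi_{\underline\lambda}$ be the linear form whose value on such a monomial is
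\[
\prod_a\Delta_a^{\age(\mu_a)/2}\,\frac{n_a!}{\dim\lambda_a}\,\frac{\chi^{\lambda_a}(\mu_a)}{\prod_j\mu_{a,j}}
\]
if $|\mu_a|=n_a$ for all $a$, and is zero otherwise. We set
\begin{equation}\label{eq:char}
\omega^{(n)}_{g,N}(v_1,\dots,v_N)=\sum_{\underline\lambda}\Delta_{\underline\lambda}^{\,g-1}\prod_{i=1}^N\chi_{\underline\lambda}(v_i).
\end{equation}

\textit{Proof of Theorem C.} By Teleman's theorem \cite{Te}, in the form stated in \cite{PPZ}, we have
\[
(\Omega^X)^t=R.\bigoplus_a\omega_a,
\]
where $\omega_a$ is the rank one theory with $\omega_a(e_a,\dots,e_a)=\Delta_a^{g-1}$ in genus $g$. Theorems A and B give
\[
\big(\Omega^{[X^{(n)}]}\big)^{t^{(n)}}=R^{(n)}.\bigoplus_{n_1+\dots+n_m=n}\ \bigotimes_a\Sym^{n_a}\omega_a.
\]

It remains to evaluate $\Sym^k\omega_a$ on the monomials $\prod_j\sa_{\mu^i_j}(e_a)$. The class $\omega_a^\bullet$ is the constant $\Delta_a^{h-1}$, with $h$ given by \eqref{eq:RH}. By the formula of Frobenius, the degree of $\tau$ is
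\[
\prod_i|\Aut(\mu^i)|\cdot\sum_{|\lambda|=k}\Big(\frac{k!}{\dim\lambda}\Big)^{2g-2}\prod_i\frac{|C_{\mu^i}|\,\chi^\lambda(\mu^i)}{\dim\lambda},
\]
where $C_\mu\subset S_k$ is the conjugacy class of cycle type $\mu$. Since $|\Aut(\mu)|\,|C_\mu|=k!/\prod_j\mu_j$, we arrive at \eqref{eq:char}.

Character tables are invertible, so the forms $\chi_{\underline\lambda}$ are a basis of the dual of $\CF_n(H)$. Hence $\omega^{(n)}$ is semisimple. The Givental action does not change the degree $0$ part of a CohFT, so the quantum cohomology of $[X^{(n)}]$ is semisimple at $t^{(n)}$.

Conversely, if the quantum cohomology of $X$ at $t$ is not semisimple, it contains a nilpotent element $\delta\neq0$. Then $\delta^{(n)}\neq0$, and it is nilpotent by \eqref{eq:derivation}.
\qed

\begin{rmk}
The eigenvalues of quantum multiplication by $I_{(2)}$ are
\[
\chi_{\underline\lambda}(I_{(2)})=\sum_a\Delta_a^{1/2}\,\mathrm{c}(\lambda_a),
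\]
where $\mathrm c(\lambda)$ is the sum of the contents of $\lambda$.

As a check on the rule $R(z/k)$, consider the CohFT of Hodge classes, whose symmetric powers are given by Hurwitz--Hodge classes. Orbifold Riemann--Roch \cite{Ts} assigns to a cycle of length $k$ a factor in which each Bernoulli number $B_{2l}$, which multiplies $z^{2l-1}$, is replaced by
\[
\sum_{j=0}^{k-1}B_{2l}(j/k)=k^{1-2l}B_{2l}.
\]
This is the substitution $z\mapsto z/k$.
\end{rmk}

\subsection{Tautological classes}

\begin{cor}\label{cor:taut}
Let $X$ be a smooth projective variety.
\begin{itemize}
\item[(i)] If all GW classes of $X$ are tautological, then so are those of $[X^{(n)}]$.
\item[(ii)] The genus-$0$ classes of $[X^{(n)}]$ are determined by the descendent invariants of $X$ in all genera.
\end{itemize}
\end{cor}
\textit{Proof.} (i) We must show that $\tau_*\sigma^*$ preserves tautological classes; compare \cite{SvZ}. The boundary of $\Hbar$ has normal crossings. Near a stratum, the smoothing parameter of every node of the source is a power of the smoothing parameter of the twisted node under it. By the excess intersection formula, the pullback of a boundary stratum of $\Mbar^\bullet$ is a combination of strata of $\Hbar$, multiplied by powers of the classes $\psi'+\psi''$ at nodes of the target.

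On such a stratum, the $\psi$-classes of the source are multiples of those of the target by \eqref{eq:psi}. The class $\kappa_l$ of a component of the source is the class $\kappa_l$ of its image times the degree, since the logarithmic dualising sheaves correspond. Every connected component of the stratum is proper and quasi-finite over a product of moduli spaces of curves of the same dimension. By the projection formula, its contribution is a rational multiple of a tautological class.

(ii) The cohomology of $\Mbar_{0,N}$ is spanned by strata. By the splitting axiom, it suffices to know the numbers
\[
\int_{\Mbar_{0,N}}\Omega^{[X^{(n)}]}_{0,N}(v)=\int_{\sigma_*[Adm]}(\Omega^X)^\bullet(\delta^i_j).
\]
For covers of rational curves, the class $\sigma_*[Adm]$ is tautological \cite{FP}. The integral of a GW class of $X$ against a tautological class is determined by the descendent invariants of $X$, again by the splitting axiom and \cite{KM}.
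\qed

\medskip
The hypothesis of (i) holds for curves \cite{Ja} and for smooth complete intersections in projective spaces \cite{ABPZ}. The proof of (ii) does not extend to $g>0$, because $\sigma_*[Adm]$ need not be tautological in that case \cite{GP}.

\end{document}
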